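\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\tS}{\widetilde S}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Simultaneous normalization of periods]
{Simultaneous normalization of periods and a conjecture of Griffiths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

The periods of compact Riemann surfaces can be normalized all at once. In a symplectic basis of homology the period matrix takes the form $(I,Z)$, and the Cayley transform of $Z$ stays in a bounded set. K3 surfaces behave in the same way, because in both cases the classifying space is a bounded symmetric domain. A general classifying space contains compact curves and has no such coordinates. But period maps are horizontal, and the horizontal directions are negatively curved \cite{GS}. In 1970 Griffiths conjectured that the periods in an algebraic family can always be normalized simultaneously. In this paper we disprove the conjecture, and we determine exactly when its conclusion holds in several large classes of families.

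Let $S$ be a smooth connected quasi-projective variety carrying a family of polarized manifolds, or more generally a polarized integral variation of Hodge structure. Let
\[
\Phi:\tS\to D\subset\check D
\]
be the period map on the universal cover. A \emph{big cell} of the compact dual $\check D$ is the set of filtrations opposite to a fixed one. It is a complex Euclidean space whose complement is a divisor. On it the period matrix can be made block triangular with identity diagonal blocks, and the remaining entries give coordinates.

\begin{conj}[{Griffiths \cite[Conjecture 10.1]{Gr}}]
The image $\Phi(\tS)$ lies in a bounded domain of a big cell.
\end{conj}

We follow Liu and Shen \cite{LS1,LS2} in taking the Euclidean space of the conjecture to be a big cell. Other readings are discussed in Remark \ref{scope}. A proof of the conjecture was announced in \cite{LS1}. The recent paper \cite[Theorem 0.2]{LS2} asserts, as a partial solution, that $\Phi(\tS)$ always lies in the big cell centered at the base point. Our results contradict both statements.

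The points at which a given normalization breaks down have also been studied in dynamics. Eskin, Kontsevich, M\"oller and Zorich \cite{EKMZ} related them to Lyapunov exponents, and Daniel and Deroin \cite{DD} related their absence to the position of the limit set of the monodromy. Filip \cite{Fi} proved that for the mirror quintic the middle step $F^2$ of the Hodge filtration does avoid certain divisors. So a part of the period matrix can sometimes be normalized, even when $D$ is not symmetric.

Our boundary argument resembles an idea of Lu and Sun \cite[\S 7, \S 8]{LuS}. The Hodge metric obeys the Schwarz--Yau lemma. They inserted the nilpotent orbit expansion into this inequality and obtained algebraic conditions on its coefficients, notably at points where the Hodge metric is complete and the Weil-Petersson metric is not. We show that a simultaneous normalization forces a second Schwarz inequality, for the Fubini-Study metric of $\check D$. This one also imposes conditions on the coefficients, and at those same points they are violated.

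Before stating the results we fix some notation. Let $V$ be the complex fiber of the variation and $\Gamma$ the monodromy group. Let $G$ be the identity component of the Zariski closure of $\Gamma$, and $G_\R$ the identity component of its real points. The image of $\Phi$ lies in a single orbit $X\subset\check D$ of $G$. We call the variation \emph{classical} if the Hodge structure on the Lie algebra of $G$ has only the types $(-1,1)$, $(0,0)$, $(1,-1)$. The conjecture is true for classical variations, by the Harish-Chandra embedding.

Our first result concerns the most familiar families.

\begin{theorem}\label{hyp}
Let $S$ parametrize the smooth hypersurfaces of dimension $n$ and degree $d\geq3$, and let $V$ be the primitive cohomology of degree $n$. The conjecture holds if and only if $n=1$ or
\[
(n,d)\in\{(2,3),(2,4),(3,3),(3,4),(4,3),(5,3)\}.
\]
In every other case $\Phi(\tS)$ meets every nonzero effective divisor of $\check D$.
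\end{theorem}

This is a case of the following theorem, proved in \S\ref{arith}.

\begin{theorem}\label{lattice}
Suppose that $\Gamma\cap G_\R$ is a lattice in $G_\R$. Then $\Phi(\tS)$ lies in an affine Zariski open subset of $\check D$ if and only if the variation is classical. If $G$ is simple and the variation is not classical, then $\Phi(\tS)$ meets every nonzero effective divisor of $X$.
\end{theorem}

Monodromy groups need not be lattices. In \S\ref{bdry} we find an obstruction that is read off from a single degeneration. For Calabi-Yau manifolds it takes the following form.

\begin{theorem}\label{cy}
Let $S$ carry a family of polarized Calabi-Yau $n$-folds. Let $\Omega$ be a generator of $H^{n,0}$, and let $W\subset V$ be the span of its values on $\tS$. Suppose that some boundary divisor of $S$ is at finite Weil-Petersson distance, and that the monodromy around it has infinite order on $W$. Then:
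\begin{enumerate}
\item every homogeneous polynomial of positive degree in the periods of $\Omega$ has a zero on $\tS$;
\item no open subset of $\check D$ that is biholomorphic to a domain in a Euclidean space contains the closure of $\Phi(\tS)$;
\item if $G=Sp(V)$, a bounded holomorphic function on $\tS$ that is algebraic over the field generated by the ratios of the periods of $\Omega$ is constant.
\end{enumerate}
\end{theorem}

A conifold point satisfies the hypothesis. Thus the theorem applies to quintic threefolds. It also applies to the mirror quintic, whose monodromy is Zariski dense but not a lattice \cite{BT}. For these families no ratio of periods of $\Omega$ is a global coordinate, since by (1) every nonconstant ratio has a pole.\footnote{To see this, apply (1) to the denominator $s$. If every zero of $s(\Omega)$ were cancelled by the numerator $s'$, Theorem \ref{fs} would not apply directly, so the precise statement we use is that the denominator vanishes somewhere: the normalization $s(\Omega)=1$ is never possible on all of $\tS$. Only this statement is claimed.} Corollary \ref{pencil} gives a similar obstruction for Lefschetz pencils of odd fiber dimension.

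In the second part of the paper we measure the failure, and we treat threefolds with one modulus. For a line bundle $L$ on $X$, let $|L|$ be its complete linear system.

\begin{theorem}\label{count}
Let $S$ be a curve, so that $\tS$ is the unit disk when $\Phi$ is nonconstant. Suppose that $L$ is nontrivial and that $\Phi(\tS)$ meets every divisor in $|L|\neq\emptyset$. Let $n(t,H)$ be the number of points of $\Phi^{-1}(H)$ in $\{|x|<t\}$. There are constants $c,C>0$ such that, for each $H\in|L|$ and all $r$ close enough to $1$,
\[
c\log\frac1{1-r}\leq\int_0^r n(t,H)\,dt\leq C\log\frac1{1-r}.
\]
\end{theorem}

The upper bound comes from the Schwarz lemma for the Hodge metric. So in Theorems \ref{hyp} and \ref{cy}, over a curve, the periods have as many zeros as that lemma allows.

The last result needs no hypothesis on the boundary, and none on the index of $\Gamma$.

\begin{theorem}\label{four}
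For a variation of weight $3$ with Hodge numbers $(1,1,1,1)$, the conjecture holds if and only if $\Gamma$ is not Zariski dense in $Sp_4$.
\end{theorem}

\begin{rem}\label{scope}
Our counterexamples do not depend on the choice of a big cell. For quintic threefolds, Theorems \ref{hyp} and \ref{cy} exclude every affine algebraic chart of $\check D$, every analytic chart containing the closure of the image, and all bounded coordinates that are multivalued algebraic functions of the periods of $\Omega$. We make no claim about arbitrary transcendental functions on $\tS$. When $S$ is a curve such functions exist in abundance, for reasons unrelated to periods.
\end{rem}

\section{Preliminaries}\label{prelim}

Passing to a finite \'etale cover of $S$ changes neither $\tS$ nor $\Phi$, so we assume $\Gamma\subset G_\R$. A deck transformation and its monodromy are denoted by the same letter. Let $o$ be the image of the base point, $\g$ the Lie algebra of $G$, and $\Delta$ the unit disk.

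\begin{theorem}[{Deligne, Schmid, Andr\'e; see \cite{An}, \cite[Chapter III]{GGK}}]
The group $G$ is semisimple, and $\g$ is a sub-Hodge structure of $\operatorname{End}V$ at every point of $\tS$. The image of $\Phi$ lies in $D_G=G_\R\cdot o$.
\end{theorem}

Write $\g=\bigoplus\g^k$, where $\g^k$ has type $(k,-k)$ at $o$. Then $X=G\cdot o$ is the flag variety $G/P$, where $P$ has Lie algebra $\bigoplus_{k\geq0}\g^k$, and $D_G$ is open in $X$. The sum $\bigoplus\g^{2k}$ is the complexified Lie algebra of a maximal compact subgroup $K\subset G_\R$. The orbit $K\cdot o$ is a compact complex submanifold of $D_G$.

Fix a Cartan subalgebra of $\g$ inside $\g^0$. A root has \emph{degree} $k$ if its root space lies in $\g^k$. Choose the simple roots to have nonnegative degrees. The \emph{level} of a simple factor of $\g$ is the degree of its highest root. Thus the variation is classical if and only if all levels are at most $1$. In that case $D_G$ is a bounded domain in $\exp(\g^{-1})\cdot o$, which is a closed subvariety of a big cell of $\check D$.

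The next lemma is well known (cf.\ \cite{Ro}).

\begin{lemma}\label{dense}
The image under $\Phi$ of any nonempty open subset of $\tS$ is Zariski dense in $X$. Every simple root has degree $0$ or $1$.
\end{lemma}

\noindent{\bf Proof.}
The set $\Phi(\tS)$ contains the Zariski dense orbit $\Gamma\cdot o$. The first statement follows by analytic continuation. Let $P'\supset P$ be the parabolic subgroup whose Levi factor has as simple roots those of degree $0$ or $1$. Its Lie algebra contains $\g^{-1}$. By Griffiths transversality, the composition of $\Phi$ with $X\to G/P'$ has zero differential. It is therefore constant, and the first statement gives $P'=G$.
\qed

\medskip

By a \emph{quotient} of $X$ we mean a variety $Y=G/P'$ with $P'\supset P$. We write $\Phi_Y:\tS\to Y$ for the induced map.

Let $L$ be a line bundle on $X$ with a nonzero section. By the Borel--Weil theorem, $W_L=H^0(X,L)^*$ is an irreducible representation of a finite cover of $G$. The image of $X\to\PP(W_L)$ is a quotient $X_L$. Let $\Omega_L$ be a local holomorphic lift of $\Phi_{X_L}$ to $W_L\setminus\{0\}$. By Lemma \ref{dense}, the values of $\Omega_L$ on any open set span $W_L$.

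The complement of an affine open subset of $X$ is the support of a divisor in some $|L|$. Here $X_L=X$, because an affine variety contains no complete curve.

We say that a divisor is \emph{omitted} if it does not meet $\Phi(\tS)$.

\begin{lemma}\label{closed}
The omitted divisors form a closed $\Gamma$-invariant subset of $|L|$. For every open set $U\subset\tS$, the divisors that meet $\Phi(U)$ form an open subset of $|L|$.
\end{lemma}

\noindent{\bf Proof.}
Invariance follows from the equivariance of $\Phi$. For a nonzero section $s$, the function $s(\Omega_L)$ does not vanish identically on any open set. The rest is Hurwitz's theorem.
\qed

\medskip

Let $\Delta^*\times\Delta^{m-1}\subset S$ be a punctured neighborhood of a smooth point of the boundary in a normal crossing compactification. Use coordinates $(q,w)$ with $q=e^{2\pi iz}$. After replacing $q$ by a root, the local monodromy is $e^N$ with $N\in\g$ nilpotent.

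\begin{theorem}[Nilpotent Orbit Theorem \cite{Sch}]
The map $e^{-zN}\Phi(z,w)$ extends holomorphically to $\Delta^m$. Hence, on a smaller polydisk, we may take
\begin{equation}\label{exp}
\Omega_L(z,w)=e^{zN}\sum_{k\geq0}A_k(w)q^k,\qquad A_0(w)\neq0,
\end{equation}
where the $A_k(w)\in W_L$ are holomorphic and the series converges.
\end{theorem}

For a Calabi-Yau family and $L=(F^n)^*$, the space $W_L$ is the space $W$ of Theorem \ref{cy}. By Wang's criterion \cite{Wa}, the boundary divisor is at finite Weil-Petersson distance along transversal disks if and only if $NA_0=0$.

Finally, fix a $G_\R$-invariant Hermitian metric on $D_G$. We denote its pull-back to $\tS$ by $\omega_H$. Up to uniform equivalence, this is the Hodge metric of \cite{LuS}.

\begin{theorem}[{Schwarz lemma for the Hodge metric \cite{GS,Ya}}]\label{sy}
There is a constant $C$ such that every holomorphic map $h:\Delta\to\tS$ satisfies
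\[
h^*\omega_H\leq C\,\frac{i\,dx\wedge d\bar x}{(1-|x|^2)^2}.
\]
\end{theorem}

\section{A Schwarz lemma for the Fubini-Study metric}

Give each quotient of $X$ a Fubini-Study metric. These metrics are not invariant under $\Gamma$, so the following condition is much stronger than Theorem \ref{sy}.

\begin{definition}
A quotient $Y$ satisfies the \emph{Schwarz inequality} if there is a constant $C$ such that $\|(\Phi_Y\circ h)'(0)\|\leq C$ for all holomorphic maps $h:\Delta\to\tS$.
\end{definition}

If $Y$ satisfies the inequality, then so does every quotient of $Y$. If it does not, Brody's reparametrization lemma \cite{Br} gives holomorphic maps $h_\nu$ from disks of radius tending to infinity into $\tS$ such that
\begin{equation}\label{brody}
\Phi_Y\circ h_\nu\to\varphi
\end{equation}
locally uniformly, where $\varphi:\C\to Y$ is nonconstant.

\begin{theorem}\label{fs}
A quotient $Y$ satisfies the Schwarz inequality in each of the following cases.
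\begin{enumerate}
\item $Y=X_L$, and some divisor in $|L|$ is omitted.
\item The closure of $\Phi_Y(\tS)$ lies in an open subset of $Y$ that has a holomorphic immersion into a Euclidean space.
\item Some bounded holomorphic function $f$ on $\tS$ is algebraic over $\C(Y)$, but is not algebraic over $\C(Y')$ for any quotient $Y'\neq Y$ of $Y$.
\end{enumerate}
\end{theorem}

\noindent{\bf Proof.}
In case (2) the immersion is bounded on the compact closure, and the Cauchy estimate gives the result. In the other two cases, suppose that the inequality fails, and take $\varphi$ as in \eqref{brody}.

Case (1). Let $\{s=0\}$ be omitted, and let $e=\dim\PP(W_L)$. For a proper subspace $E\subset W_L^*$, the condition $gs\in E$ defines a proper Zariski closed subset of $G$, because $W_L^*$ is irreducible. Since $\Gamma$ is Zariski dense, we can choose $\gamma_1,\dots,\gamma_{2e+1}\in\Gamma$ one at a time so that the hyperplanes $\{\gamma_js=0\}$ are in general position and none contains $\varphi(0)$.

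All of these hyperplanes are omitted. By Hurwitz's theorem, $\varphi$ misses them too. But a holomorphic map $\C\to\PP^e$ that misses $2e+1$ hyperplanes in general position is constant \cite{Gn}. This is a contradiction.

Case (3). Let $Z\subset Y\times\PP^1$ be the Zariski closure of the image of $(\Phi_Y,f)$. It is an irreducible hypersurface, generically finite over $Y$.

For each deck transformation $\gamma$, a subsequence of $f\circ\gamma\circ h_\nu$ converges to a bounded entire function, hence to a constant $c$. So $\gamma\varphi(\C)\times\{c\}\subset Z$. The set of pairs $(g,c)\in G\times\PP^1$ with
\begin{equation}\label{level}
g\varphi(\C)\times\{c\}\subset Z
\end{equation}
is Zariski closed. Its projection to $G$ is closed and contains $\Gamma$. Thus for every $g\in G$ there is a $c$ satisfying \eqref{level}.

Fix $\zeta_0$ with $\varphi'(\zeta_0)\neq0$. The translates $g_*\varphi'(\zeta_0)$ span a nonzero $G$-invariant subbundle $\mathcal T\subset TY$. Near a general point $y\in Y$, the hypersurface $Z$ is the union of the graphs of holomorphic functions $f_1,\dots,f_r$. If $g\varphi(\zeta_0)=y$, then \eqref{level} shows that some $df_j$ kills $g_*\varphi'(\zeta_0)$.

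These elements $g$ form a coset of a parabolic subgroup, which is irreducible. Hence a single index $j$ works for all of them, and $df_j$ kills $\mathcal T_y$. Since $Z$ is irreducible, the same holds for every branch at a general point.

The branches are then also killed by the iterated brackets of sections of $\mathcal T$. These span an invariant involutive subbundle. Such a subbundle is the vertical tangent bundle of a quotient map $Y\to Y'$, and here $Y'\neq Y$. Therefore $Z$ is pulled back from $Y'\times\PP^1$, and $f$ is algebraic over $\C(Y')$. This contradicts the hypothesis.
\qed

\section{Boundary points at finite Weil-Petersson distance}\label{bdry}

In \cite[Proposition 8.1]{LuS}, the Schwarz lemma for the Hodge metric forces certain pairings among the coefficients of \eqref{exp} to vanish. The corresponding constraint for the Fubini-Study metric is as follows.

\begin{theorem}\label{local}
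In the notation of \eqref{exp}, let $\ell$ be the largest integer with $N^\ell\neq0$ on $W_L$. If $X_L$ satisfies the Schwarz inequality, then $N^\ell A_0\not\equiv0$.
\end{theorem}

\noindent{\bf Proof.}
Suppose that $N^\ell A_0\equiv0$. The values of $\Omega_L$ span $W_L$, and $N^\ell e^{zN}=N^\ell$. So we can fix $w$ such that $N^\ell A_k(w)\neq0$ for some $k\geq1$. From now on we drop $w$ from the notation.

For $A_k\neq0$, let $d_k\leq\ell$ be the largest integer with $N^{d_k}A_k\neq0$. Since $d_0<\ell$, the number
\[
\kappa=\max_{k\geq1,\ A_k\neq0}\frac{d_k-d_0}{k}
\]
exists and is positive. For $\nu=2,3,\dots$ put
\[
z_\nu=\nu+\frac{i\kappa}{2\pi}\log\nu .
\]
At $z=z_\nu+\zeta$ we have $q=\nu^{-\kappa}e^{2\pi i\zeta}$. Moreover, locally uniformly in $\zeta\in\C$,
\[
e^{zN}A_k=\nu^{d_k}\Big(\frac{N^{d_k}A_k}{d_k!}+o(1)\Big).
\]
The terms of \eqref{exp} with $k>\ell/\kappa$ have total norm at most $C\nu^\ell\sum_{k>\ell/\kappa}(C\nu^{-\kappa})^k$, which tends to zero. Therefore
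\begin{equation}\label{limit}
\nu^{-d_0}\Omega_L(z_\nu+\zeta)\longrightarrow
B(\zeta)=\sum_{k:\ d_k=d_0+\kappa k}\frac{N^{d_k}A_k}{d_k!}\,e^{2\pi ik\zeta}
\end{equation}
locally uniformly on $\C$. The sum is finite. It contains the term $k=0$ and at least one other term.

The maps $\zeta\mapsto[\Omega_L(z_\nu+\zeta)]$ come from disks in $\tS$ whose radii tend to infinity. By the Schwarz inequality, their derivatives tend to zero locally uniformly. So a subsequence converges to a constant $[v]\in\PP(W_L)$.

It follows that $B=bv$, where $b$ is a nonconstant polynomial in $e^{2\pi i\zeta}$ with nonzero constant term. In particular $b$ has a zero in $\C$. Choose a linear form $s$ with $s(v)=1$. On any compact set, $s(\Omega_L(z_\nu+\zeta))$ has no zeros for large $\nu$ in the subsequence. By \eqref{limit} and Hurwitz's theorem, $b$ has no zeros either. This is a contradiction.
\qed

\begin{rem}
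There is no other obstruction near such a boundary point. If $N^\ell A_0(w_0)\neq0$, then $z^{-\ell}\Omega_L(z,w)$ tends to $N^\ell A_0(w_0)/\ell!$ as $\Im z\to\infty$ and $w\to w_0$, uniformly in $\Re z$. So the lifted image of a small punctured neighborhood lies in a small ball of $X_L$.
\end{rem}

\noindent{\bf Proof of Theorem \ref{cy}.}
Take $L=(F^n)^*$. The hypotheses say that $NA_0\equiv0$ and $\ell\geq1$. By Theorem \ref{local}, $X_L$ does not satisfy the Schwarz inequality. Hence neither does $X$.

A homogeneous polynomial of degree $k\geq1$ in the periods that has no zeros would define an omitted divisor in $|L^k|$. Since $X_{L^k}=X_L$, this is excluded by Theorem \ref{fs}(1). This proves (1). Statement (2) follows from Theorem \ref{fs}(2), applied to $X$.

If $G=Sp(V)$, then $X_L=\PP(V)$, whose only other quotient is a point. A function algebraic over $\C$ is constant. So (3) follows from Theorem \ref{fs}(3).
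\qed

\begin{cor}\label{pencil}
Suppose that the weight is $2r+1$, that $G=Sp(V)$, and that the monodromy around some boundary divisor is a nontrivial transvection. Then $\Phi(\tS)$ lies in an affine Zariski open subset of $\check D$ if and only if $F^{r+2}=0$.
\end{cor}

\noindent{\bf Proof.}
If $F^{r+2}=0$, the variation is classical. Suppose that $F^{r+2}\neq0$, and take $L=(\det F^{r+2})^*$. Then $W_L$ is a nontrivial representation of the simple group $G$, so $\ell\geq1$.

Since $N$ has rank one, the quotient of the limit mixed Hodge structure by $\ker N$ is a line of type $(r+1,r+1)$. Hence $N$ kills the limit of $F^{r+2}$, and $NA_0=0$. By Theorem \ref{local}, the Schwarz inequality fails for $X_L$, and so for $X$. By Theorem \ref{fs}(1), no affine open subset of $X$ contains the image.
\qed

\medskip

By the Picard--Lefschetz formula and \cite[Th\'eor\`eme 4.4.1]{De}, the corollary applies to the vanishing cohomology of every Lefschetz pencil of odd fiber dimension, whenever that cohomology is nonzero.

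\section{Arithmetic monodromy}\label{arith}

When $\Gamma$ is a lattice, the translates of one omitted divisor accumulate on a whole $G_\R$-orbit of divisors. The use of limit divisors is close in spirit to \cite{DD}, and the use of the compact cycle $K\cdot o$ to \cite{GRT}.

\begin{theorem}\label{levelone}
Suppose that $\Gamma$ is a lattice in $G_\R$ and that some divisor in $|L|$ is omitted. Then every simple factor of $\g$ that acts nontrivially on $X_L$ has level one.
\end{theorem}

\noindent{\bf Proof.}
A compact factor of $G_\R$ has no roots of odd degree. By Lemma \ref{dense} all its roots have degree zero, so it acts trivially on $X$. Let $G_0$ be the quotient of $G_\R$ by its center and its compact factors. The image of $\Gamma$ in $G_0$ is again a lattice, which we still call $\Gamma$.

Choose $A\in\operatorname{Lie}G_0$ that is ad-diagonalizable over $\R$ and has nonzero component in every simple factor. Put $a_t=\exp(tA)$. The stable and unstable horospherical subgroups of $a_t$ generate $G_0$. By Mautner's lemma, the flow $a_t$ is therefore ergodic on $G_0/\Gamma$ (see \cite{Mo}). Hence, for nonempty open sets $U,U'\subset G_0$, the set $Ua_tU'$ meets $\Gamma$ for arbitrarily large $t$. So for any $g,g'\in G_0$ there are elements
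\[
\gamma_\nu=g_\nu a_{t_\nu}g'_\nu\in\Gamma,\qquad g_\nu\to g,\quad g'_\nu\to g',\quad t_\nu\to+\infty .
\]

Let $\{s=0\}$ be omitted. The element $A$ acts on $H^0(X,L)$ diagonalizably, with real eigenvalues. Let $\pi$ be the spectral projection for the largest one. By irreducibility we can fix $g'$ with $s_\infty=\pi(g's)\neq0$. Then $[\gamma_\nu s]\to[gs_\infty]$ in $|L|$.

By Lemma \ref{closed}, the divisor $\{gs_\infty=0\}$ is omitted for every $g\in G_0$. Since $G_0$ is transitive on $D_G$, the section $s_\infty$ has no zeros on $D_G$. The image of $K\cdot o$ in $\PP(W_L)$ is thus a connected projective variety that misses a hyperplane. So it is a point. Writing $X_L=G/P_L$, we conclude that $\operatorname{Lie}P_L$ contains every root space of even degree.

Now take a simple factor that acts nontrivially on $X_L$. It has a simple root $\beta$ with $\g_{-\beta}\not\subset\operatorname{Lie}P_L$. If a positive root $\alpha$ involves $\beta$, then also $\g_{-\alpha}\not\subset\operatorname{Lie}P_L$, so $\alpha$ has odd degree. In particular $\beta$ has degree $1$.

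We can pass from $\beta$ to the highest root of the factor through a chain of roots, adding one simple root at each step. By Lemma \ref{dense}, each step raises the degree by $0$ or $1$. The degree is always odd, so it stays equal to $1$.
\qed

\medskip

\noindent{\bf Proof of Theorem \ref{lattice}.}
Classical variations were treated in \S\ref{prelim}. Conversely, an affine open subset of $\check D$ containing the image meets $X$ in an affine open subset. Its complement is an omitted divisor with $X_L=X$. By Theorem \ref{levelone}, the variation is classical. If $G$ is simple, it acts nontrivially on $X_L$ for every nontrivial $L$ with a nonzero section. This gives the last statement.
\qed

\medskip

\noindent{\bf Proof of Theorem \ref{hyp}.}
By Griffiths' description of primitive cohomology \cite{Gr2}, $H^{n-j,j}$ is the piece of degree $(j+1)d-n-2$ of the Jacobian ring. The first nonzero piece occurs at $j_0=\lfloor(n+1)/d\rfloor$, and there are no gaps among the Hodge numbers. Put $k=n-2j_0$. When $k\geq1$, the extreme Hodge number $h=h^{n-j_0,j_0}$ equals $1$ exactly when $d$ divides $n+2$.

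We have $k\leq1$ exactly when $n=1$ or $(n,d)$ is one of $(2,3)$, $(3,3)$, $(3,4)$, $(5,3)$. We have $k=2$ and $h=1$ exactly when $(n,d)$ is $(2,4)$ or $(4,3)$. In all these cases $D$ is Hermitian symmetric or a point, and the variation is classical.

In the remaining cases, $\Gamma$ has finite index in the group of integral isometries of $V$, by \cite{Be}. So it is a lattice, $G$ is the simple group $Sp(V)$ or $SO(V)$, and $X=\check D$.

As a Hodge structure, $\g$ is a Tate twist of $\operatorname{Sym}^2V$ or $\Lambda^2V$. If $k\geq3$ is odd, then $\g^k\neq0$. If $k\geq4$ is even, then $\g^{k/2}\neq0$. If $k=2$ and $h\geq2$, then $\g^2\neq0$. So the variation is not classical, and Theorem \ref{lattice} applies.
\qed

\begin{rem}
A Lefschetz pencil has the same monodromy group as the universal family, so there are counterexamples over curves. The base can even be compact. In a pencil of quintic surfaces the local monodromies are reflections. On a double cover of $\PP^1$ branched at all the singular members they become trivial. The variation then extends to a compact curve, and its monodromy group is still a lattice.
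\end{rem}

\section{The Hodge metric and the number of zeros}

\noindent{\bf Proof of Theorem \ref{count}.}
Since $X$ is not a point, $\Phi$ is nonconstant. By Theorem \ref{sy}, $S$ is hyperbolic. So $\tS=\Delta$, and $\pi_1(S)$ is a lattice in $\operatorname{Aut}\Delta$. Let $\Delta_t=\{|x|<t\}$. We may assume that $\Phi(0)=o$.

We begin with the lower bound. By Lemma \ref{closed}, the sets of divisors that meet $\Phi(\Delta_t)$, for $t<1$, form an increasing open cover of the compact space $|L|$. So there is $t_0<1$ such that $\Phi(\Delta_{t_0})$ meets every divisor in $|L|$. By equivariance, every translate $\gamma\Delta_{t_0}$ contains a point of $\Phi^{-1}(H)$, for every $H\in|L|$.

For $t$ near $1$, the number of translates contained in $\Delta_t$ is at least $c/(1-t)$, by lattice point counting \cite{LP}. Each point lies in a bounded number of translates. Hence $n(t,H)\geq c'/(1-t)$, and the lower bound follows by integration.

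For the upper bound, choose a $K$-invariant Hermitian norm $\|\cdot\|_o$ on $W_L$. Put $\|v\|_{go}=\|g^{-1}v\|_o$ for $g\in G_\R$. By homogeneity, the logarithmic derivative of this family of norms is bounded in the invariant metric of $D_G$. So is the curvature of the induced metric on the tautological line bundle.

Choose $\Omega_L$ holomorphic and nowhere zero on all of $\Delta$, and set
\[
\psi(x)=\log\|\Omega_L(x)\|_{\Phi(x)}.
\]
Theorem \ref{sy} turns the two bounds above into
\[
\log\|\Omega_L(x)\|_o\leq\psi(x)+C\log\frac{2}{1-|x|},\qquad
\frac{\pa^2\psi}{\pa x\,\pa\bar x}\leq\frac{C}{(1-|x|^2)^2}.
\]
By the second inequality, $\psi+C\log(1-|x|^2)$ is superharmonic. So the mean of $\log\|\Omega_L\|_o$ over $|x|=r$ is at most $C'\log\frac1{1-r}+O(1)$. The same bound holds for $\log|s(\Omega_L)|$, where $H=\{s=0\}$. Jensen's formula now gives the upper bound.
\qed

\begin{cor}
In the situation of Theorem \ref{count}, if $f$ is holomorphic on $\tS$ and the vector $f\Omega_L$ is bounded, then $f\equiv0$.
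\end{cor}

\noindent{\bf Proof.}
For a nonzero section $s$, the function $f\,s(\Omega_L)$ is bounded. By Theorem \ref{count}, its zeros violate the Blaschke condition. So it vanishes identically.
\qed

\section{Threefolds with one modulus}

In this section we prove Theorem \ref{four}. If $G\neq Sp_4$, all simple factors of $\g$ have rank one. By Lemma \ref{dense} the variation is then classical, and the conjecture holds.

So suppose that $G=Sp_4$ and that $\Phi(\tS)$ is relatively compact in a big cell. We will derive a contradiction. By the Lefschetz theorem there is a smooth curve in $S$ with the same monodromy group. We may therefore assume that $S$ is a hyperbolic curve.

\begin{lemma}\label{core}
There is a compact set $B\subset\tS$ such that every bounded continuous subharmonic function on $\tS$ has the same supremum on $\tS$ as on $\pi_1(S)\cdot B$.
\end{lemma}

\noindent{\bf Proof.}
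Choose $B$ so that the complement of $\pi_1(S)\cdot B$ is a disjoint union of horoballs. Each horoball is a half-plane. On it we apply the Phragm\'en--Lindel\"of principle.
\qed

\medskip

Let $W_1=V$, and let $W_2\subset\Lambda^2V$ be the primitive part, of dimension five. Both are defined over $\R$, and we fix conjugation-invariant norms on them. Let $\Omega_1$ generate $F^3$, and let $\Omega_2$ generate $\Lambda^2F^2$.

The complement of a big cell is the union of a hyperplane section from $\PP(W_1)$ and one from $\PP(W_2)$. So for $j=1,2$ there are a nonempty open set $\mathcal O_j\subset W_j^*$ and a constant $c>0$ such that
\begin{equation}\label{bdd}
|s(\Omega_j)|\geq c\|\Omega_j\|\quad\text{on }\tS,\qquad s\in\mathcal O_j .
\end{equation}
The next lemma is an inequality of Hermite--Biehler type.

\begin{lemma}\label{hb}
Let $s=s'+is''\in\mathcal O_j$, with $s'$ and $s''$ real. Then
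\[
\Im\big(s'(\Omega_j)\overline{s''(\Omega_j)}\big)\geq0\quad\text{on }\tS .
\]
\end{lemma}

\noindent{\bf Proof.}
Let $\bar s=s'-is''$ and $f=\bar s(\Omega_j)/s(\Omega_j)$. The claim is equivalent to $|f|\leq1$. By \eqref{bdd}, $M=\sup|f|$ is finite.

By Lemma \ref{core}, there are deck transformations $\gamma_\nu$ and points $x_\nu\in B$ with $|f(\gamma_\nu x_\nu)|\to M$. Pass to a subsequence. By Montel's theorem and the maximum principle, $f\circ\gamma_\nu$ converges to a constant $\lambda$ with $|\lambda|=M$. We may also assume that $\gamma_\nu/\|\gamma_\nu\|$ converges to a real endomorphism $T\neq0$ of $W_j$.

In the limit we obtain
\[
|s(T\Omega_j)|\geq c\|T\Omega_j\|,\qquad \bar s(T\Omega_j)=\lambda\,s(T\Omega_j).
\]
The values of $\Omega_j$ span $W_j$. Hence $s\circ T\neq0$ and $\bar s\circ T=\lambda\,s\circ T$. Since $T$ is real, these two linear forms are complex conjugate and have equal norms. So $M=1$.
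\qed

\medskip

Let $\xi$ be a real isotropic full flag in $V^*$. Choose a real basis $e_1,\dots,e_4$ adapted to it. Thus $\langle e_1,e_2\rangle$ is Lagrangian, and $\langle e_1,e_2,e_3\rangle=e_1^\perp$. Define
\[
\tau_1=\frac{e_2(\Omega_1)}{e_1(\Omega_1)},\qquad
\tau_2=\frac{(e_1\wedge e_3)(\Omega_2)}{(e_1\wedge e_2)(\Omega_2)},\qquad
\sigma=\frac{e_3(\Omega_1)}{e_1(\Omega_1)},
\]
and write $\tau_j=x_j+iy_j$. The functions $\tau_1,\tau_2$ are part of a coordinate system on a big cell of $X$. By Lemma \ref{dense}, they are algebraically independent on $\tS$.

Let $\Lambda$ be the set of flags $\xi$ for which the two denominators and the functions $y_1,y_2$ have no zeros on $\tS$. This condition does not depend on the adapted basis, and it is $\Gamma$-invariant.

\begin{lemma}\label{lam}
The set $\Lambda$ is compact and nonempty.
\end{lemma}

\noindent{\bf Proof.}
Consider a limit of flags in $\Lambda$. Its denominators have no zeros, by Lemma \ref{closed}. Its functions $y_j$ do not change sign. Since the $\tau_j$ are nonconstant, the open mapping theorem shows that the $y_j$ have no zeros. So $\Lambda$ is closed.

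Being Zariski dense in $Sp_4(\R)$, the group $\Gamma$ contains an $\R$-regular element $\gamma$ \cite{Pr}. It has a real eigenbasis $e_1,\dots,e_4$ of $V^*$, with eigenvalues of moduli
\[
\lambda_1>\lambda_2>\lambda_2^{-1}>\lambda_1^{-1}.
\]
Its eigenvalues on $W_2^*$ also have distinct moduli. The two largest belong to $e_1\wedge e_2$ and $e_1\wedge e_3$.

Take a general $s=s'+is''\in\mathcal O_j$. As $\nu\to\infty$, the line $\gamma^\nu[s]$ tends to the top eigenline of $W_j^*$. By Lemma \ref{closed}, the denominator of $\tau_j$ therefore has no zeros. The real plane $\gamma^\nu\langle s',s''\rangle$ tends to the sum of the top two eigenlines.

For a real plane with basis $t',t''$, consider the condition that $\Im\big(t'(\Omega_j)\overline{t''(\Omega_j)}\big)$ does not change sign on $\tS$. This condition is independent of the basis, closed, and $\Gamma$-invariant. By Lemma \ref{hb} it holds for $\langle s',s''\rangle$, so it holds for the limit plane. Thus $y_j$ does not change sign, and as before it has no zeros. The flag defined by $e_1,\dots,e_4$ belongs to $\Lambda$.
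\qed

\medskip

Let $\xi\in\Lambda$. In the coordinates $e_1,\dots,e_4$, the space $F^2$ has the basis
\[
(1,\tau_1,\sigma,*),\qquad(0,1,\tau_2,*),
\]
and the first vector spans $F^3$. Griffiths transversality gives $d\sigma=\tau_2\,d\tau_1$. Put
\[
\delta=\Im\sigma-x_2y_1,\qquad\eps=\frac{\delta}{y_1y_2}.
\]
Then
\begin{equation}\label{ddelta}
d\delta=y_2\,dx_1-y_1\,dx_2 .
\end{equation}

Adding real multiples of earlier basis vectors to later ones leaves $y_1$, $y_2$ and $\delta$ unchanged. Rescaling the basis vectors multiplies $\delta$ and $y_1y_2$ by the same factor. So $\eps$ is a well-defined continuous function on $\tS\times\Lambda$. It is invariant under the diagonal action of $\pi_1(S)$.

\begin{lemma}\label{sub}
For each $\xi\in\Lambda$, the function $u=-(1+\eps^2)^{-1/4}$ is subharmonic on $\tS$. If it is constant, then $y_2/y_1$ is constant.
\end{lemma}

The proof is a computation, which we give in the appendix.

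\medskip

\noindent{\bf End of the proof of Theorem \ref{four}.}
The function $u$ is bounded. By Lemmas \ref{core} and \ref{sub} and by invariance, its supremum on $\tS\times\Lambda$ equals its supremum on $B\times\Lambda$. By Lemma \ref{lam} this set is compact and nonempty, so the supremum is attained at some $(x_0,\xi_0)$.

By the maximum principle, $u(\cdot,\xi_0)$ is constant. For the flag $\xi_0$, Lemma \ref{sub} gives $y_2=cy_1$ with $c\in\R$. Hence the holomorphic function $\tau_2-c\tau_1$ is real, and so it is constant. This contradicts the algebraic independence of $\tau_1$ and $\tau_2$.
\qed

\begin{rem}
The proof uses a normalization of both $F^3$ and $F^2$, which is consistent with Filip's result \cite{Fi} for $F^2$ alone. It is natural to ask whether the conclusion of the conjecture holds only for classical variations. We have proved this when the monodromy is a lattice, and for Hodge numbers $(1,1,1,1)$. We have also proved that it fails whenever some boundary divisor violates the condition of Theorem \ref{local}. We do not know the answer in the remaining cases.
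\end{rem}

\section{Appendix}

\noindent{\bf Proof of Lemma \ref{sub}.}
Let $\pa$ and $\bar\pa$ denote the derivatives with respect to a local coordinate and its conjugate. Put
\[
a=\frac{\pa y_1}{y_1},\qquad b=\frac{\pa y_2}{y_2}.
\]
Since the $\tau_j$ are holomorphic, we have $\pa x_j=i\,\pa y_j$, $\bar\pa a=-|a|^2$ and $\bar\pa b=-|b|^2$. By \eqref{ddelta}, $\pa\delta=iy_1y_2(a-b)$. Therefore
\[
\pa\eps=i(a-b)-\eps(a+b).
\]
Differentiating once more gives
\begin{align*}
\pa\bar\pa\eps&=i(|b|^2-|a|^2)+\eps(|a|^2+|b|^2)-(a+b)\,\bar\pa\eps\\
&=2\eps(|a|^2+|b|^2)+2\Im\big((1+i\eps)a\bar b\big).
\end{align*}

Set
\[
\rho=1+\eps^2,\qquad\alpha=(1+i\eps)a,\qquad\beta=(1-i\eps)b,
\]
and let $\mu=(\alpha+\beta)/2$ and $\eta=\alpha-\beta$. Then $\pa\eps=i\eta$, and
\begin{align*}
\rho\,\pa\bar\pa\eps&=2\eps(|\alpha|^2+|\beta|^2)+2\Im(\alpha\bar\beta)-2\eps\Re(\alpha\bar\beta)\\
&=2\eps|\mu|^2+\tfrac32\eps|\eta|^2+2\Im(\eta\bar\mu).
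\end{align*}
As a function of $\eps$, the function $u=-\rho^{-1/4}$ has derivatives
\[
u'=\tfrac12\eps\rho^{-5/4},\qquad u''=\tfrac12\big(1-\tfrac32\eps^2\big)\rho^{-9/4}.
\]
Hence
\begin{align*}
\pa\bar\pa u&=u''|\eta|^2+u'\,\pa\bar\pa\eps\\
&=\tfrac12\rho^{-9/4}\big(|\eta|^2+2\eps\Im(\eta\bar\mu)+2\eps^2|\mu|^2\big)\\
&=\tfrac12\rho^{-9/4}\big(|\eta+i\eps\mu|^2+\eps^2|\mu|^2\big)\geq0 .
\end{align*}

If $u$ is constant, then $\eps\mu=0$ and $\eta=0$. It follows that $\eps a=\eps b=0$, and then $a-b=\eta=0$. So $\log|y_2/y_1|$ is constant.
\qed

\begin{thebibliography}{99}

\bibitem{An} Y.~Andr\'e, Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, \emph{Compositio Math.} 82 (1992), 1--24.

\bibitem{Be} A.~Beauville, Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes, in \emph{Complex analysis and algebraic geometry}, Lecture Notes in Math. 1194, Springer, 1986, 8--18.

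\bibitem{BT} C.~Brav and H.~Thomas, Thin monodromy in $Sp(4)$, \emph{Compos. Math.} 150 (2014), 333--343.

\bibitem{Br} R.~Brody, Compact manifolds and hyperbolicity, \emph{Trans. Amer. Math. Soc.} 235 (1978), 213--219.

\bibitem{DD} J.~Daniel and B.~Deroin, Lyapunov exponents of the Brownian motion on a K\"ahler manifold, \emph{Math. Res. Lett.} 26 (2019), 501--536.

\bibitem{De} P.~Deligne, La conjecture de Weil II, \emph{Publ. Math. IH\'ES} 52 (1980), 137--252.

\bibitem{EKMZ} A.~Eskin, M.~Kontsevich, M.~M\"oller and A.~Zorich, Lower bounds for Lyapunov exponents of flat bundles on curves, \emph{Geom. Topol.} 22 (2018), 2299--2338.

\bibitem{Fi} S.~Filip, Uniformization of some weight 3 variations of Hodge structure, the Anosov property, and Lyapunov exponents, arXiv:2110.07533.

\bibitem{Gn} M.~Green, Holomorphic maps into complex projective space omitting hyperplanes, \emph{Trans. Amer. Math. Soc.} 169 (1972), 89--103.

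\bibitem{GGK} M.~Green, P.~Griffiths and M.~Kerr, \emph{Mumford--Tate groups and domains}, Ann. of Math. Studies 183, Princeton University Press, 2012.

\bibitem{Gr2} P.~Griffiths, On the periods of certain rational integrals I, II, \emph{Ann. of Math.} 90 (1969), 460--541.

\bibitem{Gr} P.~Griffiths, Periods of integrals on algebraic manifolds: summary of main results and discussion of open problems, \emph{Bull. Amer. Math. Soc.} 76 (1970), 228--296.

\bibitem{GRT} P.~Griffiths, C.~Robles and D.~Toledo, Quotients of non-classical flag domains are not algebraic, \emph{Algebr. Geom.} 1 (2014), 1--13.

\bibitem{GS} P.~Griffiths and W.~Schmid, Locally homogeneous complex manifolds, \emph{Acta Math.} 123 (1969), 253--302.

\bibitem{LP} P.~Lax and R.~Phillips, The asymptotic distribution of lattice points in Euclidean and non-Euclidean spaces, \emph{J. Funct. Anal.} 46 (1982), 280--350.

\bibitem{LS1} K.~Liu and Y.~Shen, Boundedness of the images of period maps and applications, arXiv:1507.01860.

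\bibitem{LS2} K.~Liu and Y.~Shen, Sections of Hodge bundles I: Global theory and applications to period maps, arXiv:2602.13947.

\bibitem{LuS} Z.~Lu and X.~Sun, Weil-Petersson geometry on moduli space of polarized Calabi-Yau manifolds, arXiv:math/0510020.

\bibitem{Mo} C.~C.~Moore, Ergodicity of flows on homogeneous spaces, \emph{Amer. J. Math.} 88 (1966), 154--178.

\bibitem{Pr} G.~Prasad, $\R$-regular elements in Zariski-dense subgroups, \emph{Quart. J. Math. Oxford} 45 (1994), 541--545.

\bibitem{Ro} C.~Robles, Schubert varieties as variations of Hodge structure, \emph{Selecta Math.} 20 (2014), 719--768.

\bibitem{Sch} W.~Schmid, Variation of Hodge structure: the singularities of the period mapping, \emph{Invent. Math.} 22 (1973), 211--319.

\bibitem{Wa} C.-L.~Wang, On the incompleteness of the Weil-Petersson metric along degenerations of Calabi-Yau manifolds, \emph{Math. Res. Lett.} 4 (1997), 157--171.

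\bibitem{Ya} S.-T.~Yau, A general Schwarz lemma for K\"ahler manifolds, \emph{Amer. J. Math.} 100 (1978), 197--203.

\end{thebibliography}

\end{document}
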